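\documentclass[oneside,english]{amsart}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dds}{dd^{\#}}
\newcommand{\Tan}{\operatorname{Tan}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Intersections and singularities of positive super currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed, weakly positive super current of bi-degree $(p,p)$ on $\R^n$ is locally dominated by $(\dds u)^p$ for a convex function $u$. From this we obtain the real counterpart of Siu's theorem, which was asked for by Lagerberg: the upper level sets of Lelong numbers are exactly the closed sets which lie locally in finitely many delta-convex graphs of co-dimension $p$. We also prove that any two closed, positive super currents have a wedge product, which is weakly continuous and extends the stable intersection of tropical cycles, and that closed, strongly positive super currents have unique tangent cones.
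\end{abstract}

\maketitle
\tableofcontents

In complex analysis there are two basic questions about closed, positive currents of higher bi-degree: what do their singularities look like, and when can two of them be multiplied? The first is answered by Siu's theorem \cite{Siu}, which says that the points with Lelong number at least $c>0$ form an analytic set. The second was raised by Demailly \cite{De}, and has an answer only under additional hypotheses (see \cite{DS}). Lagerberg \cite{La} developed a real theory, that of super currents on $\R^n$, in which convex functions replace plurisubharmonic functions and tropical varieties replace analytic sets. It has since become the local model for forms and currents on Berkovich spaces \cite{CLD}. His intersection theory covers the products $\dds f_1\wedge\dots\wedge\dds f_p$ with $f_i$ convex. He asked whether Siu's theorem has a real version, and observed that the level sets need not be tropical varieties. The difficulty in both questions is that a current of bi-degree $(p,p)$ has no convex potential when $p>1$.

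In this paper we settle both questions for super currents of all bi-degrees. Our basic result, Theorem \ref{thm:dom}, provides a substitute for the missing potential. For every closed, weakly positive $(p,p)$-current $T$ there is locally a convex function $u$ such that
\[
T\le(\dds u)^p ,
\]
and the Lipschitz constant of $u$ is controlled by the $p$-th root of the mass of $T$. We deduce in Theorem \ref{thm:siu} that the sets $\{x:\nu(T,x)\ge c\}$ are precisely the closed sets contained locally in finitely many graphs of co-dimension $p$ whose coordinates are differences of convex functions. No exceptional null set is needed, and the number of graphs is bounded in terms of the mass. In Theorem \ref{thm:prod} we show that any two closed, positive currents have a wedge product, with no assumption on their regularity or relative position, and that this product is jointly continuous for weak convergence. On tropical cycles it is the stable intersection. Finally, closed, strongly positive currents have unique tangent cones at every point, and at infinity when their degree is finite (Theorem \ref{thm:tan}). This leads to a general form of Bezout's theorem. The existence of a continuous product and the uniqueness of tangent cones both fail in the complex setting.

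Let us describe the closest earlier work. Products of a closed, positive super current with currents $\dds u$ are studied in \cite{EZ}. Gubler and K\"unnemann \cite{GK} and Mihatsch \cite{Mi} multiply polyhedral currents with smooth coefficients. Babaee and Dinh \cite{BD} show that the complex current of a tropical cycle can be intersected with any closed, positive current, and a Bezout inequality for this product is proved in \cite{BDG}. In all these results one factor is polyhedral or a product of $(1,1)$-currents. On the side of singularities, the case $p=1$ of Theorem \ref{thm:siu} is essentially due to Zaj\'\i\v cek \cite{Za} and Pavlica \cite{Pa}. For $p>1$, the rectifiability theory of measures satisfying linear differential equations \cite{ADHR} describes sets of positive density only to first order and up to null sets.

\section{Positive super forms and currents}\label{sec:pos}

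We use the formalism of \cite{La}. A $(p,q)$-form on an open set $\Omega\subset\R^n$ is an expression $\sum\alpha_{IJ}(x)\,dx_I\wedge d\xi_J$ with $|I|=p$, $|J|=q$ and smooth coefficients. A current is such an expression with distributions as coefficients. We put
\[
d=\sum dx_i\wedge\partial_{x_i},\qquad d^{\#}=\sum d\xi_i\wedge\partial_{x_i},\qquad \beta=\sum dx_i\wedge d\xi_i,\qquad\omega_n=\beta^n/n!,
\]
and identify $g\,\omega_n$ with the measure $g\,dx$. The map $J$ exchanges $dx_i$ and $d\xi_i$. An affine map acts on the $d\xi_i$ by the same matrix as on the $dx_i$, and preserves integrals if its determinant is $\pm1$.

Throughout, $k=n-p$ and $B_r=B(0,r)$, and $\kappa_k$ is the volume of the unit ball in $\R^k$. The letter $C$ denotes positive constants depending only on $n$. We fix a smooth, radial probability density $\rho$ which is positive in $B_1$ and zero elsewhere, put $\rho_\epsilon(x)=\epsilon^{-n}\rho(x/\epsilon)$, and write $T_\epsilon=T\star\rho_\epsilon$ for functions and currents.

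A constant $(p,p)$-form $\tau=(-1)^{p(p-1)/2}\sum\tau_{IJ}\,dx_I\wedge d\xi_J$ is identified with the bilinear form $(\tau_{IJ})$ on $\Lambda^p\R^n$. We always assume it to be symmetric. For a subspace $L$ of co-dimension $p$, with orthonormal conormals $n_1,\dots,n_p$, let
\[
e_L=n_1\wedge J(n_1)\wedge\dots\wedge n_p\wedge J(n_p).
\]

\begin{defn}
The form $\tau$ is \emph{strongly positive} if it is a non-negative combination of forms $e_L$, and \emph{pure} if it is a linear combination of such forms. It is \emph{positive} if $(\tau_{IJ})$ is positive semidefinite. It is \emph{weakly positive} if $\tau(v,v)\ge0$ for every decomposable $p$-vector $v$.
\end{defn}

Strongly positive forms are positive and pure, and positive forms are weakly positive. For $p=1$ every form is pure and the three notions of positivity coincide. All four properties are preserved by linear pull-backs, and the first three are preserved by wedge products. The product of a weakly positive and a strongly positive form is weakly positive.

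If $v$ is a unit $p$-vector spanning $L$, then $\tau\wedge e_L=\tau(v,v)\omega_n$, and $\tau(v,v)$ is the scalar product of the matrices of $\tau$ and $e_{L^\perp}$. Hence
\begin{equation}\label{eq:pure}
\text{a pure form with $\tau(v,v)=0$ for all decomposable $v$ is zero.}
\end{equation}

\begin{lem}\label{lem:point}
Let $\tau$ be a weakly positive $(p,p)$-form, and let $\alpha$ be a positive definite $(1,1)$-form with $\tau\wedge\alpha^k\le\lambda\alpha^n$. Then $C\lambda\alpha^p-\tau$ is weakly positive. It is positive if $\tau$ is positive, and $C\lambda\alpha^p\pm\tau$ are strongly positive if $\tau$ is pure.
\end{lem}

\begin{proof}
After a linear change of coordinates, $\alpha=\beta$. Since $\tau\wedge\beta^k=k!\,(\operatorname{tr}\tau)\,\omega_n$, we have $\operatorname{tr}\tau\le n!\lambda$. The trace can be computed in any orthonormal basis, so $0\le\tau(v,v)\le n!\lambda$ for every decomposable unit vector $v$. The matrix of $\beta^p$ is $p!$ times the identity, and the first two statements follow.

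If $\tau$ is pure, \eqref{eq:pure} now gives $|\tau|\le C\lambda$. Thus $\tau=\sum c_ie_{L_i}$ with $|c_i|\le C\lambda$, in a fixed basis of the space of pure forms. It remains to note that $\beta^p\pm e_L$ are strongly positive, as one sees in an orthonormal basis adapted to $L$.
\end{proof}

A $(p,p)$-current $T$ has one of the four properties if the constant form with coefficients $\langle T_{IJ},\phi\rangle$ has it for every test function $\phi\ge0$. The properties are stable under regularization and weak limits. (In \cite{La} the term strongly positive is reserved for the currents $\dds f_1\wedge\dots\wedge\dds f_p$. These are strongly positive in our sense.) We call $T$ closed if $dT=0$; by symmetry, $d^{\#}T=0$ as well. If $T$ is weakly positive, its \emph{trace measure}
\[
\Theta_T=\sum T_{II}=T\wedge\beta^k/k!
\]
is a positive measure.

\begin{defn}
A closed current is \emph{admissible} if it is positive, or if it is weakly positive and pure.
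\end{defn}

By the proof of Lemma \ref{lem:point}, the coefficients of an admissible current are measures bounded by $C\Theta_T$. A weakly convergent sequence of admissible currents therefore has locally bounded mass, and converges in the sense of measures. Some restriction of this kind is needed to speak of products, since a weakly positive current need not have measure coefficients (cf. \cite[Section 3]{La}).

For $T$ admissible and $u$ convex we put $\dds u\wedge T=\dds(uT)$, as in \cite{BT,La,EZ}. If $T_j\to T$ weakly and $u_j\to u$ locally uniformly, then $u_jT_j\to uT$, so this product is continuous. By approximating $u$ with smooth convex functions we see that the product is admissible, that it has the same positivity properties as $T$, and that iterated products do not depend on the order of the factors. We will use the following Chern--Levine--Nirenberg inequality.

\begin{prop}\label{prop:cln}
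Let $T$ be a closed, weakly positive $(p,p)$-current on an open set $U$, and let $K\subset U$ be compact. Let $u_1,\dots,u_l$ be convex on $U$, with $l\le k$. Assume that $T$ is admissible or that the $u_i$ are smooth. Then
\[
\Theta_{T\wedge\dds u_1\wedge\dots\wedge\dds u_l}(K)\le C_{K,U}\,\Theta_T(U)\prod_i\sup_U|u_i|.
\]
\end{prop}

\begin{proof}
By induction it suffices to treat $l=1$. Let $\chi\ge0$ be a test function on $U$ equal to $1$ on $K$. Then
\[
\int\chi\,T\wedge\dds u\wedge\beta^{k-1}=\int u\,T\wedge\dds\chi\wedge\beta^{k-1}.
\]
Since $A\beta\pm\dds\chi\ge0$ for some constant $A$, the measure $T\wedge\dds\chi\wedge\beta^{k-1}$ is bounded by $k!A\,\Theta_T$.
\end{proof}

For $a\in\R^n$ and $r>0$, let $T_{a,r}$ be the current with coefficients $r^pT_{IJ}(a+rx)$. Then
\[
\Theta_{T_{a,r}}(E)=r^{-k}\Theta_T(a+rE).
\]
Rescaling commutes with products. Moreover $(\dds u)_{a,r}=\dds u_{a,r}$, where the function $u_{a,r}(x)=(u(a+rx)-u(a))/r$ has the same Lipschitz constant as $u$. We call $T$ a \emph{cone} if $T_{0,r}=T$ for all $r$.

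If $T$ is closed and weakly positive, then $r^{-k}\Theta_T(B(a,r))$ increases with $r$ \cite[Section 3]{La}. We can thus define the \emph{Lelong number} and, for currents on all of $\R^n$, the \emph{degree}:
\[
\nu(T,a)=\lim_{r\to0}\frac{\Theta_T(B(a,r))}{\kappa_kr^k},\qquad \deg T=\lim_{r\to\infty}\frac{\Theta_T(B_r)}{\kappa_kr^k}.
\]
Monotonicity also shows that $\nu(T,\cdot)$ is upper semicontinuous, and that $\Theta_T$ vanishes on sets of $k$-dimensional Hausdorff measure $\mathcal H^k$ zero.

\section{Domination of currents}

\begin{thm}\label{thm:dom}
Let $1\le p\le n$, and let $T$ be a closed, weakly positive $(p,p)$-current on $B(a,2r)$ with $M=r^{-k}\Theta_T(B(a,2r))<\infty$. There is a convex function $u$ on $\R^n$, with Lipschitz constant at most $CM^{1/p}$, such that the following hold on $B(a,r)$.
\begin{enumerate}
\item The current $(\dds u)^p-T$ is weakly positive.
\item If $T$ is positive, then $(\dds u)^p-T$ is positive.
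\item If $T$ is pure, then $(\dds u)^p\pm T$ are strongly positive.
\end{enumerate}
If $T$ is defined on $\R^n$ and has finite degree, the same holds on all of $\R^n$ with $M=\deg T$.
\end{thm}

By Lemma \ref{lem:point}, we should look for a function $u$ with $T\wedge(\dds u)^k\le(\dds u)^n$. We will find it as a fixed point, by solving a Monge--Amp\`ere equation whose right hand side depends on the unknown. Closedness is only used to bound the total mass of this right hand side, so we first prove a statement in which it does not appear.

\begin{prop}\label{prop:dom}
Let $R$ be a weakly positive $(p,p)$-current with compact support in $\R^n$, and let $M>0$. Assume that
\begin{equation}\label{eq:hyp}
\langle R,(\dds v)^k\rangle\le M
\end{equation}
for every smooth, convex, $1$-Lipschitz function $v$ on $\R^n$. Then there is a convex, $1$-Lipschitz function $u$ such that $CM(\dds u)^p-R$ is weakly positive. This current is positive if $R$ is positive, and $CM(\dds u)^p\pm R$ are strongly positive if $R$ is pure.
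\end{prop}

We need the theorem of Brenier and McCann \cite{Br,Mc1,Mc2}, in the following form. Let $D$ be an open ball, and let $f$ be a positive, continuous function on $\overline D$ with integral $\kappa_n$. Then there is a convex function $w$ on $D$, unique up to a constant, such that $\nabla w$ pushes $f\,dx$ forward to Lebesgue measure on $B_1$. It is $1$-Lipschitz, and
\begin{equation}\label{eq:ma}
\det\nabla^2w=f\quad\text{almost everywhere in }D.
\end{equation}
Here $\nabla^2w$ is the density of the absolutely continuous part of the Hessian of $w$.

\begin{proof}[Proof of Proposition \ref{prop:dom}]
Fix $0<\delta<1$ and a ball $D$, centered at the origin, which contains the $7$-neighbourhood of $\Supp R$. Let $\mathcal K$ be the set of convex, $1$-Lipschitz functions on $\overline D$ which vanish at the origin. It is a compact, convex subset of $C(\overline D)$. We extend each $u\in\mathcal K$ to a convex, $1$-Lipschitz function on $\R^n$ by the formula $\inf_{y\in D}(u(y)+|x-y|)$.

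\emph{Step 1: the fixed point.} For $u\in\mathcal K$, define the function $g_u\ge0$ by
\[
g_u\,\omega_n=R_{3\delta}\wedge(\dds u_{3\delta})^k .
\]
It is smooth and supported in $D$, and $u\mapsto g_u$ is continuous for uniform convergence. Applying \eqref{eq:hyp} to the translates of $u_{3\delta}$, we get
\[
\int g_u=\int\rho_{3\delta}(h)\,\big\langle R,(\dds u_{3\delta}(\cdot+h))^k\big\rangle\,dh\le M .
\]
On $\overline D$ we put
\[
f_u=\frac{\kappa_n}{2M}\Big(g_u+\frac{2M-\int g_u}{|D|}\Big).
\]
This function has integral $\kappa_n$, and
\begin{equation}\label{eq:flow}
f_u\ge\frac{\kappa_n}{2M}\,g_u,\qquad f_u\ge\frac{\kappa_n}{2|D|}.
\end{equation}
Let $\Phi(u)\in\mathcal K$ be the function which the theorem of Brenier and McCann associates to $f_u$.

The map $\Phi$ is continuous. Indeed, suppose that $u_j\to u$, and let $w$ be the limit of a subsequence of $\Phi(u_j)$. Along this subsequence $\nabla\Phi(u_j)\to\nabla w$ almost everywhere, by convexity, and $f_{u_j}\to f_u$ uniformly. Hence $\nabla w$ pushes $f_u\,dx$ forward to Lebesgue measure on $B_1$, and $w=\Phi(u)$ by uniqueness. Schauder's theorem now gives $u\in\mathcal K$ with $\Phi(u)=u$.

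\emph{Step 2: a pointwise inequality.} There is a constant $A$, depending only on $n$, such that
\[
\rho_\delta(y-\cdot)\le A\rho_{3\delta}(x-\cdot)\qquad\text{whenever }|x-y|\le\delta,
\]
since $\rho$ has a positive lower bound on $B_{2/3}$. For such $x$ and $y$, the form $AR_{3\delta}(x)-R_\delta(y)$ is therefore weakly positive, and $A\,\dds u_{3\delta}(x)-\dds u_\delta(y)$ is positive.

Fix $y\in\Supp R_\delta$ and put $\alpha=\dds u_\delta(y)$. Replacing one factor at a time, we obtain
\begin{equation}\label{eq:harnack}
R_\delta(y)\wedge\alpha^k\le A^{k+1}g_u(x)\,\omega_n\qquad\text{for }|x-y|\le\delta .
\end{equation}
The singular part of the Hessian of $u$ is positive, so the matrix of $\alpha$ is at least $\int\rho_\delta(y-x)\nabla^2u(x)\,dx$. The function $\det^{1/n}$ is concave and increasing on positive semidefinite matrices. Since $u=\Phi(u)$, equation \eqref{eq:ma} gives
\[
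(\det\alpha)^{1/n}\ge\int\rho_\delta(y-x)f_u(x)^{1/n}\,dx\ge\min_{|x-y|\le\delta}f_u(x)^{1/n}.
\]
By \eqref{eq:flow} and \eqref{eq:harnack}, the form $\alpha$ is positive definite and
\[
R_\delta(y)\wedge\alpha^k\le CM\alpha^n .
\]
Lemma \ref{lem:point} now shows that $CM(\dds u_\delta)^p-R_\delta$ is weakly positive at $y$, with the stated improvements when $R$ is positive or pure. Outside $\Supp R_\delta$ this is trivially true.

\emph{Step 3: the limit.} The fixed point $u$ depends on $\delta$, but the functions $u_\delta$ are convex and $1$-Lipschitz, and are bounded by $1$ at the origin. Along a sequence $\delta\to0$ they converge locally uniformly to a convex, $1$-Lipschitz function $\tilde u$. Then $(\dds u_\delta)^p\to(\dds\tilde u)^p$ and $R_\delta\to R$. The constant $C$ does not depend on $\delta$, and the positivity properties pass to the limit. Thus $\tilde u$ has the required properties.
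\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dom}]
If $M=0$ we take $u=0$. Otherwise we rescale, so that $a=0$ and $r=1$. Let $\chi$ be a test function on $B_2$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. If $v$ is smooth, convex and $1$-Lipschitz, then $|v-v(0)|\le2$ on $B_2$, and Proposition \ref{prop:cln} gives
\[
\langle\chi T,(\dds v)^k\rangle\le CM .
\]
We apply Proposition \ref{prop:dom} to $R=\chi T$, and multiply the resulting function by $CM^{1/p}$.

For the last statement, note that $r^{-k}\Theta_T(B_{2r})\le C\deg T$ for all $r$. We apply the first part on $B_{2r}$, normalize $u(0)=0$, and take a locally uniform limit along a sequence $r\to\infty$.
\end{proof}

\begin{cor}\label{cor:diff}
A closed, weakly positive and pure current on $B(a,2r)$ is, on $B(a,r)$, a difference of two closed, strongly positive currents. Their masses on $B(a,r)$ are at most $C\,\Theta_T(B(a,2r))$.
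\end{cor}

\begin{proof}
For $p=0$ there is nothing to prove. For $p\ge1$, write $T=((\dds u)^p+T)-(\dds u)^p$, and estimate $(\dds u)^p$ by Proposition \ref{prop:cln}.
\end{proof}

\begin{rem}
Closed, positive $(n-1,n-1)$-currents are the same as divergence-free measures with values in positive semidefinite matrices. Serre \cite{Se} used Brenier's map to prove a gain of integrability for their determinant, and our use of the transport is modelled on his. In this bi-degree, Theorem \ref{thm:dom} says that such a measure is locally bounded by the cofactor measure of the Hessian of a convex function.
\end{rem}

\section{Intersection theory of currents}

\begin{thm}\label{thm:prod}
There is a unique way of assigning a closed current $T\wedge S$ to every pair of admissible currents $T,S$ on an open subset of $\R^n$, such that the following hold.
\begin{enumerate}
\item The product commutes with restriction to open subsets.
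\item For smooth forms it is the ordinary wedge product.
\item If $T_j\to T$ and $S_j\to S$ weakly, all the currents being admissible, then $T_j\wedge S_j\to T\wedge S$ weakly.
\end{enumerate}
The product is positive (strongly positive) if both factors are. Its coefficients are measures, and if $T$ and $S$ are defined on $B(a,2r)$, then
\begin{equation}\label{eq:localbezout}
|T\wedge S|(B(a,r))\le Cr^{-n}\,\Theta_T(B(a,2r))\,\Theta_S(B(a,2r)).
\end{equation}
\end{thm}

The main point is that the product of two smooth, closed, positive forms changes in a Lipschitz way when one of them is translated, with a constant that depends only on their masses. To prove this we write the diagonal as an intersection of $n$ tropical hypersurfaces, an idea which is due to Allermann and Rau \cite{AR} in the polyhedral setting (see also \cite{Mi}). Let $T$ and $S$ have bi-degrees $(p,p)$ and $(q,q)$. We may assume that $p+q\le n$.

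\begin{lem}\label{lem:lip}
Let $T,S$ be smooth, admissible forms on $B_{10}$, and put $N=\Theta_T(B_{10})\Theta_S(B_{10})$. Let $\phi$ be a test form of bi-degree $(n-p-q,n-p-q)$ supported in $B_1$, and define
\[
F(h)=\int T(x)\wedge S(x-h)\wedge\phi(x),\qquad|h|\le1 .
\]
Then $|F(h)|\le CN\|\phi\|_{C^0}$ and $|F(h)-F(h')|\le CN\|\phi\|_{C^2}|h-h'|$.
\end{lem}

\begin{proof}
Assume first that $T$ and $S$ are positive; in this case we only use their restrictions to $B_4$. On $U=B_4\times B_4\subset\R^{2n}$, the form $P=T(x)\wedge S(y)$ is closed and positive, and $\Theta_P=\Theta_T\otimes\Theta_S$. Consider the convex functions
\[
\psi_i^h(x,y)=\max(x_i-y_i-h_i,0),
\]
and let $\Delta_h=\dds\psi_1^h\wedge\dots\wedge\dds\psi_n^h$.

We pass to the coordinates $(x,z)$ with $z=x-y$, and write $d\zeta_i=J(dz_i)$. This change has determinant $\pm1$, and
\[
\Delta_h=\delta_0(z-h)\,dz_1\wedge d\zeta_1\wedge\dots\wedge dz_n\wedge d\zeta_n .
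\]
Thus $\Delta_h$ acts on an $(n,n)$-form by pulling it back under $x\mapsto(x,x-h)$ and integrating. Let $\theta$ be a test function on $B_3$ equal to $1$ on $B_2$, and put $\Psi=\theta(y)\phi(x)$. Then
\[
F(h)=\langle P\wedge\Delta_h,\Psi\rangle .
\]

The functions $\psi_i^h$ are uniformly bounded on $U$. By Proposition \ref{prop:cln}, the product of $P$ with at most $n$ currents of the form $\dds\psi_i^h$ or $\dds\psi_i^{h'}$ has mass at most $CN$ on $\overline B_1\times\overline B_3$. This gives the first estimate. For the second, we change $h$ into $h'$ one coordinate at a time, and find
\[
F(h)-F(h')=\sum_{i=1}^n\Big\langle(\psi_i^h-\psi_i^{h'})\,P\wedge\bigwedge_{j<i}\dds\psi_j^{h'}\wedge\bigwedge_{j>i}\dds\psi_j^{h},\ \dds\Psi\Big\rangle .
\]
Since $|\psi_i^h-\psi_i^{h'}|\le|h-h'|$, the estimate follows.

If $T$ or $S$ is instead weakly positive and pure, Corollary \ref{cor:diff} writes it on $B_5$ as a difference of closed, positive currents of controlled mass. We apply the positive case to the regularizations of these currents, and let the parameter tend to zero.
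\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prod}]
Properties (1)--(3) force $T\wedge S=\lim T_\epsilon\wedge S_\epsilon$, which proves uniqueness. Existence is a local question. After rescaling, we may assume that $T$ and $S$ are defined near $\overline B_{10}$, and work with test forms $\phi$ supported in $B_1$.

Let $T_j\to T$ and $S_j\to S$ be any smooth, admissible approximations near $\overline B_{10}$, and let $F_j$ be the corresponding functions from Lemma \ref{lem:lip}. They are uniformly bounded and uniformly Lipschitz. If $\lambda$ is a test function on $B_1$, then $S_j\star\lambda\to S\star\lambda$ smoothly on $B_2$, and so
\[
\int\lambda F_j=\langle T_j,(S_j\star\lambda)\wedge\phi\rangle\longrightarrow\langle T,(S\star\lambda)\wedge\phi\rangle .
\]
By the Arzel\`a--Ascoli theorem, $F_j$ converges uniformly to a Lipschitz function $F$ which depends only on $T$, $S$ and $\phi$. In particular $F_j(0)$ converges. This means that $T_j\wedge S_j$ has a weak limit on $B_1$ which is independent of the approximations. We define $T\wedge S$ to be this limit.

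The local definitions glue, and (1) and (2) hold. The product is closed, and inherits positivity and strong positivity from the forms $T_\epsilon\wedge S_\epsilon$. The first estimate of Lemma \ref{lem:lip} passes to the limit. It gives \eqref{eq:localbezout} if we rescale and cover $B(a,r)$ by a bounded number of balls of radius $r/11$.

Finally, $\langle T\wedge S,\phi\rangle=F(0)$, while the product of $T$ with the smooth form $S_\epsilon$ satisfies $\langle T,S_\epsilon\wedge\phi\rangle=\int\rho_\epsilon F$. Hence
\begin{equation}\label{eq:rate}
|\langle T\wedge S,\phi\rangle-\langle T,S_\epsilon\wedge\phi\rangle|\le C\epsilon\,\|\phi\|_{C^2}\,\Theta_T(\overline B_{10})\,\Theta_S(\overline B_{10}).
\end{equation}
Now let $T_j\to T$ and $S_j\to S$ be arbitrary admissible sequences. For fixed $\epsilon$ we have $\langle T_j,(S_j)_\epsilon\wedge\phi\rangle\to\langle T,S_\epsilon\wedge\phi\rangle$. The right hand side of \eqref{eq:rate} for the pair $T_j,S_j$ is $O(\epsilon)$, uniformly in $j$. This proves (3).
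\end{proof}

\begin{cor}
The currents which are locally differences of closed, positive currents generate a commutative and associative graded algebra, each homogeneous element of which is again such a difference. It contains all admissible currents. The product extends the operation $\dds u\wedge T$, and
\[
\Supp(T\wedge S)\subset\Supp T\cap\Supp S .
\]
\end{cor}

\begin{proof}
Additivity, commutativity and associativity hold for smooth, closed, positive forms, and pass to the limit by Theorem \ref{thm:prod}. The product therefore extends bilinearly to differences. Admissible currents are included by Corollary \ref{cor:diff}. The two definitions of $\dds u\wedge T$ agree because both are continuous, and the inclusion of supports follows from locality.
\end{proof}

\begin{rem}
In the complex setting there is no such product. Fix a line in $\mathbb C^2$ and a point on it, and let a second line through that point tend to the first. The product of the two currents is the Dirac mass at the chosen point, which was arbitrary. In the real setting, the intersection multiplicity of two lines tends to zero with the angle between them.
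\end{rem}

\section{Lelong numbers and Siu's theorem}

For a closed, weakly positive current $T$ and $c>0$, we put
\[
E_c(T)=\{x:\nu(T,x)\ge c\}.
\]
If $p=n$, this is a discrete set of atoms. For $p=1$ and $T=\dds\max(|x|,1)$ it can be a sphere, as noted in \cite{La}. The sets that play the role of analytic sets turn out to be the following.

\begin{defn}
Let $I\subset\{1,\dots,n\}$ have $p$ elements, and let $x'\in\R^k$ denote the coordinates with index outside $I$. A \emph{delta-convex graph} of co-dimension $p$ is a set
\[
G=\{x:\ x_i=g_i(x')-\tilde g_i(x')\text{ for all }i\in I\},
\]
where $g_i$ and $\tilde g_i$ are convex functions on $\R^k$.
\end{defn}

\begin{thm}\label{thm:siu}
Let $1\le p\le n-1$.
\begin{enumerate}
\item Let $T$ be a closed, weakly positive $(p,p)$-current on $B(a,2r)$, and put $M=r^{-k}\Theta_T(B(a,2r))$. Then $E_c(T)\cap B(a,r)$ is contained in at most $C(M/c)^p$ delta-convex graphs of co-dimension $p$. Their defining convex functions have Lipschitz constant at most $CM/c$. If $T$ is defined on $\R^n$ and has finite degree, the same holds for all of $E_c(T)$ with $M=\deg T$.
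\item A set $E\subset\R^n$ equals $E_c(T)$ for some $c>0$ and some closed, weakly positive $(p,p)$-current $T$ on $\R^n$ if and only if $E$ is closed and every bounded part of $E$ lies in finitely many delta-convex graphs of co-dimension $p$. One can then take $T=(\dds f)^p$ with $f$ convex.
\end{enumerate}
\end{thm}

We write $\partial u(x)$ for the subdifferential of a convex function. We write $V_p$ for the $p$-th intrinsic volume, defined by Steiner's formula
\[
\operatorname{Vol}(K+t\overline B_1)=\sum_p\kappa_{n-p}V_p(K)t^{n-p}.
\]
It is monotone and translation invariant, and is the $p$-dimensional volume on sets of dimension at most $p$. By Kubota's formula, it is a constant times the mean volume of the $p$-dimensional projections \cite{Sc}. The next formula belongs to the theory of Hessian measures (cf. \cite{CH}).

\begin{lem}\label{lem:lelong}
If $u$ is convex, then $\nu((\dds u)^p,a)=p!\,V_p(\partial u(a))$.
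\end{lem}

\begin{proof}
As $r\to0$, the functions $u_{a,r}$ converge locally uniformly to the support function $h$ of $K=\partial u(a)$. The current $H_p=(\dds h)^p$ is a cone, so it has no mass on the unit sphere. The Lelong number is therefore $\Theta_{H_p}(\overline B_1)/\kappa_k$.

For $v$ convex, the measure $(\dds v)^n/n!$ of a set is the volume of its image under $\partial v$ \cite{RT}. Take $v=h+t|x|^2/2$. The image of $\overline B_1$ is contained in $K+t\overline B_1$. It is all of this set, as one sees by writing a point as its nearest point in $K$ plus a normal vector. Expanding $(\dds h+t\beta)^n/n!$, we get
\[
\operatorname{Vol}(K+t\overline B_1)=\sum_p\frac{t^{n-p}}{p!}\,\Theta_{H_p}(\overline B_1),
\]
and it remains to compare coefficients.
\end{proof}

The following is a quantitative version of an argument of Zaj\'\i\v cek \cite{Za}. We denote by $\pi_I$ the projection to the coordinates with index in $I$.

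\begin{lem}\label{lem:cover}
Let $u$ be convex and $1$-Lipschitz on $\R^n$. Then the set $\{x:V_p(\partial u(x))\ge c\}$ lies in at most $Cc^{-p}$ delta-convex graphs of co-dimension $p$, defined by convex functions with Lipschitz constant at most $C/c$.
\end{lem}

\begin{proof}
Let $K=\partial u(x)\subset\overline B_1$ satisfy $V_p(K)\ge c$. By Kubota's formula, some $p$-dimensional projection of $K$ has volume at least $c/C$. That projection contains a simplex of comparable volume. Lifting its vertices, we find a $p$-simplex in $K$ of volume at least $c/C$. By the Cauchy--Binet formula, $\pi_I(K)$ has volume at least $c/C$ for some $I$ with $|I|=p$.

The volume of a convex body is at most its inradius times its surface area, and $\pi_I(K)$ lies in the unit ball of $\R^p$. Hence $\pi_I(K)$ contains a ball of radius $c/C$. It follows that it contains a cube $v+[0,s]^p$ with $v\in s\Z^p$, where $s=c/C$ does not depend on $x$. At most $Cc^{-p}$ pairs $(I,v)$ can occur in this way.

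Fix such a pair, and write $x=(x',x'')$ with $x''=\pi_I(x)$. For $w$ in the cube, let
\[
g_w(y)=\inf_{z\in\R^p}\big(u(y,z)-w\cdot z\big),\qquad y\in\R^k .
\]
If $w\in\pi_I(\partial u(x))$, the infimum for $y=x'$ is attained at $z=x''$. Thus $g_w$ is finite at one point. Since $u$ is convex and $1$-Lipschitz, $g_w$ is finite, convex and $1$-Lipschitz everywhere.

At every point $x$ belonging to the pair $(I,v)$ we have $g_w(x')=u(x)-w\cdot x''$ for all $w$ in the cube. Taking $w=v$ and $w=v+se_i$, and subtracting, we get
\[
x_i=s^{-1}\big(g_v(x')-g_{v+se_i}(x')\big),\qquad i\in I.
\]
So these points lie on a single delta-convex graph.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:siu}]
(1) We may assume that $0<M<\infty$. By Theorem \ref{thm:dom}, there is a convex, $1$-Lipschitz function $u$ with $\Theta_T\le CM\,\Theta_{(\dds u)^p}$ on $B(a,r)$, or on $\R^n$ in the global case. Lemma \ref{lem:lelong} gives
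\[
\nu(T,x)\le CM\,V_p(\partial u(x)),
\]
and the statement follows from Lemma \ref{lem:cover}.

(2) The condition is necessary by (1) and the upper semicontinuity of $\nu$. Conversely, let $E$ be a non-empty set which satisfies it. For a delta-convex graph $G$, consider the convex function
\[
u_G(x)=\sum_{i\in I}\max\big(x_i+\tilde g_i(x'),\,g_i(x')\big).
\]
At a point $x\in G$ we have $\pi_I(\partial u_G(x))=[0,1]^p$. So $\partial u_G(x)$ contains a $p$-simplex of volume at least $1/p!$, and $V_p(\partial u_G(x))\ge1/p!$.

For each integer $j\ge0$, cover the part of $E$ in the shell $\{j\le|x|\le j+1\}$ by finitely many graphs, and let $u_j$ be the sum of the corresponding functions $u_G$. If $A_j$ is large, the convex function
\[
\tilde u_j=\max\big(0,\ u_j+A_j(|x|-j+\tfrac12)\big)
\]
vanishes for $|x|\le j-1$, and equals its second argument near the shell. The sum $u=|x|^2+\sum_j\tilde u_j$ is thus locally finite. Subdifferentials add, so $V_p(\partial u(x))\ge1/p!$ for all $x\in E$.

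It remains to remove the singularities of $u$ outside $E$, which we do by taking a convex envelope (cf. \cite{KK,Pa}). Choose a continuous function $\varphi$ which equals $u$ on $E$, is smooth outside $E$, and satisfies there
\[
u<\varphi<u+\dist(\cdot,E)^2 .
\]
Let $f$ be the largest convex function below $\varphi$. Then $f\ge u$, with equality on $E$. Hence $\partial f(x)\supset\partial u(x)$ for $x\in E$.

Let $x\notin E$. As $\varphi$ grows superlinearly, there are finitely many points $y_i$ and weights $\lambda_i>0$ with sum $1$ such that $x=\sum\lambda_iy_i$ and $f(x)=\sum\lambda_i\varphi(y_i)$. If all the $y_i$ were in $E$, the convexity of $u-|x|^2$ would give
\[
f(x)=\sum\lambda_iu(y_i)\ge u(x)+\sum\lambda_i|y_i-x|^2\ge u(x)+\dist(x,E)^2>\varphi(x),
\]
which is impossible. So we may assume that $y_1\notin E$. Then
\[
f(x+h)\le f(x)+\lambda_1\big(\varphi(y_1+h/\lambda_1)-\varphi(y_1)\big).
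\]
Thus the convex function $f$ is touched from above at $x$ by a smooth function, and is differentiable at $x$.

By Lemma \ref{lem:lelong}, the current $T=(\dds f)^p$ has Lelong number at least $1$ on $E$ and $0$ elsewhere. Hence $E=E_1(T)$.
\end{proof}

We also obtain a version of Siu's decomposition formula.

\begin{cor}
Let $T$ be an admissible $(p,p)$-current with $1\le p\le n-1$, and let $E=\{x:\nu(T,x)>0\}$. Then $E$ lies in countably many delta-convex graphs of co-dimension $p$, and
\[
T=\nu(T,x)\,e_{L_x}\,\mathcal H^k|_E+R .
\]
Here $L_x$ is the approximate tangent plane of $E$ at $x$, and $R$ is the restriction of $T$ to the complement of $E$. The current $R$ has no mass on any set of $\sigma$-finite $\mathcal H^k$-measure.
\end{cor}

\begin{proof}
The first statement follows from Theorem \ref{thm:siu}. The last one holds because $\Theta_T$ has $k$-dimensional density zero outside $E$ \cite[Theorem 2.56]{AFP}.

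Let $G$ be one of the graphs. Since $\Theta_T$ vanishes on $\mathcal H^k$-null sets, $T|_G=\tau\,\mathcal H^k|_G$ for some density $\tau$. For $\mathcal H^k$-almost every $x\in G$, the graph has a tangent plane $L_x$, the point $x$ is a Lebesgue point of $\tau$, and the part of $\Theta_T$ outside $G$ has density zero at $x$ \cite[Section 2.9]{AFP}. At such a point
\[
T_{x,r}\longrightarrow\tau(x)\,\mathcal H^k|_{L_x}\qquad\text{as }r\to0 .
\]
The limit is closed, so $n_i\wedge\tau(x)=0$ for every conormal $n_i$ of $L_x$. Since $\tau(x)$ is symmetric, it is a multiple of $e_{L_x}$. Taking traces, we see that the factor is $\nu(T,x)$.
\end{proof}

In contrast with the complex case, the two terms need not be closed. This is seen from the example $\dds\max(|x|,1)$, where the first term is carried by a sphere.

\subsection{Tangent cones}

Kiselman \cite{Ki} showed that a closed, positive current in $\mathbb C^n$ may fail to have a tangent cone, already in bi-degree $(1,1)$. This does not happen for pure super currents.

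\begin{thm}\label{thm:tan}
Let $T$ be closed, weakly positive and pure; for instance, let $T$ be closed and strongly positive. Then at every point $a$ the limit
\[
\Tan_aT=\lim_{r\to0}T_{a,r}
\]
exists and is a cone. If $T$ is defined on $\R^n$ and has finite degree, the same is true of $\Tan_\infty T=\lim_{r\to\infty}T_{0,r}$.
\end{thm}

\begin{proof}
We may assume that $a=0$ and $1\le p\le n-1$, the other bi-degrees being trivial. By monotonicity, the currents $T_{0,r}$ have locally bounded mass. It therefore suffices to show that all subsequential limits $S$ are cones, and that they coincide.

Let $h_1,\dots,h_k$ be convex and positively homogeneous of degree one, and consider the positive measure $\mu=T\wedge\dds h_1\wedge\dots\wedge\dds h_k$. The same product with $T_{0,r}$ in place of $T$ is the measure $E\mapsto\mu(rE)$. Hence
\begin{equation}\label{eq:atom}
S\wedge\dds h_1\wedge\dots\wedge\dds h_k=m\,\delta_0 ,
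\end{equation}
where $m=\mu(\{0\})$ if $r\to0$ and $m=\mu(\R^n)$ if $r\to\infty$. In the second case $m$ is finite, by Proposition \ref{prop:cln} applied to $T_{0,r}$. In both cases $m$ is independent of the subsequence.

\emph{The limits are cones.} Write $S=s(x)\Theta_S$, and let $\pi_x$ be the orthogonal projection onto $x^\perp$. For $x\ne0$ we have $\dds|x|=|x|^{-1}\pi_x^*\beta$. Taking all $h_i=|x|$ in \eqref{eq:atom}, we get $s(x)\wedge(\pi_x^*\beta)^k=0$ for $\Theta_S$-almost every $x$. If $L$ is a $p$-dimensional subspace containing $x$, then $(\pi_x^*\beta)^k-e_L$ is strongly positive, and so $s(x)\wedge e_L=0$. In other words, the quadratic form $s(x)$ vanishes on all $p$-vectors $x\wedge v_2\wedge\dots\wedge v_p$.

It follows that its value on $(v_1+tx)\wedge v_2\wedge\dots\wedge v_p$ is an affine function of $t$. This function is non-negative, hence constant. The same argument applies to each $v_i$, so $s(x)$ and $\pi_x^*s(x)$ agree on decomposable vectors. By \eqref{eq:pure},
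\begin{equation}\label{eq:radial}
s(x)=\pi_x^*s(x).
\end{equation}
Write $S=\sum S_J\wedge d\xi_J$. The $S_J$ are ordinary closed currents, and by \eqref{eq:radial} they are annihilated by contraction with the radial vector field $\sum x_i\partial_{x_i}$. By Cartan's formula they are invariant under dilations. This says that $S$ is a cone.

\emph{The limits coincide.} Let $D$ be the difference of two limits. Take $h_2,\dots,h_k$ as above and smooth outside the origin, and put
\[
Q=D\wedge\dds h_2\wedge\dots\wedge\dds h_k .
\]
This is a difference of two admissible $(n-1,n-1)$-currents which are cones, so it has no mass at the origin. The Hessians of the $h_i$ at $x$ annihilate $x$. Together with \eqref{eq:radial}, this shows that the density of $Q$ at $x$ is a multiple of $e_{\R x}$. In polar coordinates $x=t\theta$ we thus have $Q=e_{\R\theta}\,dt\,d\sigma(\theta)$, for a signed measure $\sigma$ on the unit sphere. By \eqref{eq:atom}, for every test function $\chi$,
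\[
0=\langle h_1Q,\dds\chi\rangle=\int\!\!\int_0^\infty t\,h_1(\theta)\,\frac{\partial^2}{\partial t^2}\chi(t\theta)\,dt\,d\sigma(\theta)=\chi(0)\int h_1\,d\sigma .
\]
Every smooth function on the sphere is the restriction of a difference of two convex, homogeneous functions that are smooth outside the origin. Hence $\sigma=0$ and $Q=0$.

By linearity, $Q=0$ for all functions $h_2,\dots,h_k$ which are homogeneous of degree one and smooth outside the origin. The Hessian of such a function at $x$ is an arbitrary symmetric form annihilating $x$. Using a countable dense family of these functions, we conclude the following for $|D|$-almost every $x$. The density of $D$ at $x$ is a pure $(p,p)$-form on the $(n-1)$-dimensional space $x^\perp$, and its product with every strongly positive $(k-1,k-1)$-form on that space is zero. By \eqref{eq:pure} it vanishes, so $D=0$.
\end{proof}

\section{Tropical geometry}

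Let $X$ be a tropical cycle of co-dimension $p$ in $\R^n$, that is, a balanced, rational polyhedral complex, with positive weights $w_\sigma$ on its maximal cells. For each maximal cell $\sigma$, choose affine functions $\ell_1,\dots,\ell_p$ vanishing on $\sigma$ whose linear parts form a basis of the integer conormals of $\sigma$. Put
\[
[\sigma]=1_\sigma\,\dds\max(\ell_1,0)\wedge\dots\wedge\dds\max(\ell_p,0),\qquad[X]=\sum w_\sigma[\sigma].
\]
The current $[X]$ is strongly positive, and it is closed because of the balancing condition (see \cite{La,Gu}).

Let $Y$ be a second cycle, of co-dimension $q$, with $p+q\le n$. For generic $h$, the complexes $X$ and $Y+h$ meet transversally. If two maximal cells $\sigma$ and $\sigma'$ meet, their intersection is given the weight
\[
w_\sigma w_{\sigma'}[\Z^n:N_\sigma+N_{\sigma'}],
\]
where $N_\sigma$ is the lattice of integer vectors parallel to $\sigma$. The \emph{stable intersection} $X\cdot Y$ is the limit of these weighted complexes as $h\to0$ along a generic ray \cite{FS,MS}.

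\begin{prop}
We have $[X]\wedge[Y]=[X\cdot Y]$.
\end{prop}

\begin{proof}
By continuity of the product, it suffices to treat the transversal case. Near a point interior to two maximal cells $\sigma$ and $\sigma'$, the product is $w_\sigma w_{\sigma'}$ times the product of $p+q$ currents $\dds\max(\ell,0)$ with independent $\ell$. Under a linear change of the functions $\ell$, this current is multiplied by the absolute value of the determinant. It therefore equals $w_\sigma w_{\sigma'}[\sigma\cap\sigma']$ times the index, in its saturation, of the lattice spanned by the linear parts of the $\ell$. This index is $[\Z^n:N_\sigma+N_{\sigma'}]$.

The remaining points of $X\cap Y$ form a polyhedral set of dimension less than $n-p-q$, which is empty if $p+q=n$. Neither current has mass on this set.
\end{proof}

Theorem \ref{thm:prod} thus shows that stable intersection is continuous under arbitrary weak convergence, with no bound on the number of cells or on their slopes. If $[X_j]\to T$ and $[Y_j]\to S$, then $[X_j\cdot Y_j]$ converges, and its limit $T\wedge S$ depends only on $T$ and $S$.

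\subsection{Bezout's theorem}

Tangent cones reduce both local and global intersection numbers to the case of cones.

\begin{thm}
Let $T$ and $S$ be closed, strongly positive currents on $\R^n$, of bi-degrees $(p,p)$ and $(q,q)$ with $p+q\le n$. For every $a\in\R^n$,
\[
\Tan_a(T\wedge S)=\Tan_aT\wedge\Tan_aS,\qquad\nu(T\wedge S,a)=\deg(\Tan_aT\wedge\Tan_aS).
\]
If $T$ and $S$ have finite degree, then $\Tan_\infty(T\wedge S)=\Tan_\infty T\wedge\Tan_\infty S$, and
\[
\deg(T\wedge S)=\deg(\Tan_\infty T\wedge\Tan_\infty S)\le C\deg T\,\deg S .
\]
\end{thm}

\begin{proof}
The identity $(T\wedge S)_{a,r}=T_{a,r}\wedge S_{a,r}$ holds for smooth forms, and hence in general. We let $r\to0$ or $r\to\infty$, and use Theorems \ref{thm:prod} and \ref{thm:tan}. A cone has no mass on the unit sphere, so the masses of the unit ball converge. This gives the formulas for $\nu$ and $\deg$. The inequality follows from \eqref{eq:localbezout}.
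\end{proof}

When $p+q=n$, the theorem says that the total mass of the measure $T\wedge S$ depends only on the cones of $T$ and $S$ at infinity. If $f$ is a tropical polynomial, then $\Tan_\infty\dds f=\dds h$, where $h$ is the support function of the Newton polytope of $f$. Applying the theorem repeatedly to $n$ tropical hypersurfaces, we recover the formula of \cite{La} which expresses their intersection number as a mixed volume.

\begin{thebibliography}{99}

\bibitem{AR} L. Allermann and J. Rau, \emph{First steps in tropical intersection theory}, Math. Z. 264 (2010), 633--670.

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{ADHR} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch and F. Rindler, \emph{Dimensional estimates and rectifiability for measures satisfying linear PDE constraints}, Geom. Funct. Anal. 29 (2019), 639--658.

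\bibitem{BD} F. Babaee and T.-C. Dinh, \emph{Continuity of the superpotentials and slices of tropical currents}, arXiv:2506.09828.

\bibitem{BDG} F. Babaee, T.-C. Dinh and D. Green-Tripp, \emph{B\'ezout inequalities and projection formulas for analytic and tropical currents}, arXiv:2612.20779.

\bibitem{BT} E. Bedford and B. A. Taylor, \emph{The Dirichlet problem for a complex Monge--Amp\`ere equation}, Invent. Math. 37 (1976), 1--44.

\bibitem{Br} Y. Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. 44 (1991), 375--417.

\bibitem{CLD} A. Chambert-Loir and A. Ducros, \emph{Formes diff\'erentielles r\'eelles et courants sur les espaces de Berkovich}, arXiv:1204.6277.

\bibitem{CH} A. Colesanti and D. Hug, \emph{Steiner type formulae and weighted measures of singularities for semi-convex functions}, Trans. Amer. Math. Soc. 352 (2000), 3239--3263.

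\bibitem{De} J.-P. Demailly, \emph{Courants positifs et th\'eorie de l'intersection}, Gaz. Math. 53 (1992), 131--159.

\bibitem{DS} T.-C. Dinh and N. Sibony, \emph{Super-potentials of positive closed currents, intersection theory and dynamics}, Acta Math. 203 (2009), 1--82.

\bibitem{EZ} F. Elkhadhra and K. Zahmoul, \emph{Lelong--Jensen formula, Demailly--Lelong numbers and weighted degree of positive supercurrents}, arXiv:1809.00992.

\bibitem{FS} W. Fulton and B. Sturmfels, \emph{Intersection theory on toric varieties}, Topology 36 (1997), 335--353.

\bibitem{Gu} W. Gubler, \emph{Forms and currents on the analytification of an algebraic variety (after Chambert-Loir and Ducros)}, in Nonarchimedean and tropical geometry, Springer, 2016, 1--30.

\bibitem{GK} W. Gubler and K. K\"unnemann, \emph{A tropical approach to nonarchimedean Arakelov geometry}, Algebra Number Theory 11 (2017), 77--180.

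\bibitem{KK} B. Kirchheim and J. Kristensen, \emph{Differentiability of convex envelopes}, C. R. Acad. Sci. Paris S\'er. I Math. 333 (2001), 725--728.

\bibitem{Ki} C. O. Kiselman, \emph{Tangents of plurisubharmonic functions}, in International Symposium in Memory of Hua Loo Keng, Vol. II, Springer, 1991, 157--167.

\bibitem{La} A. Lagerberg, \emph{Super currents and tropical geometry}, Math. Z. 270 (2012), 1011--1050; section numbers refer to arXiv:1008.2856.

\bibitem{MS} D. Maclagan and B. Sturmfels, \emph{Introduction to tropical geometry}, American Mathematical Society, 2015.

\bibitem{Mc1} R. J. McCann, \emph{Existence and uniqueness of monotone measure-preserving maps}, Duke Math. J. 80 (1995), 309--323.

\bibitem{Mc2} R. J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. 128 (1997), 153--179.

\bibitem{Mi} A. Mihatsch, \emph{On tropical intersection theory}, arXiv:2107.12067.

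\bibitem{Pa} D. Pavlica, \emph{On the points of non-differentiability of convex functions}, Comment. Math. Univ. Carolin. 45 (2004), 727--734.

\bibitem{RT} J. Rauch and B. A. Taylor, \emph{The Dirichlet problem for the multidimensional Monge--Amp\`ere equation}, Rocky Mountain J. Math. 7 (1977), 345--364.

\bibitem{Sc} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, second edition, Cambridge University Press, 2014.

\bibitem{Se} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234.

\bibitem{Siu} Y.-T. Siu, \emph{Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent. Math. 27 (1974), 53--156.

\bibitem{Za} L. Zaj\'\i\v cek, \emph{On the differentiation of convex functions in finite and infinite dimensional spaces}, Czechoslovak Math. J. 29 (1979), 340--348.

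\end{thebibliography}

\end{document}
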